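\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\De}{\Delta_\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Private Hypothesis Selection Without Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sample complexity of differentially private density estimation in terms of the VC dimension. Let $\cH$ be any class of densities whose Scheff\'e sets have VC dimension $d$. Given samples from an arbitrary distribution $P$, our $(\ve,\delta)$-differentially private algorithm returns a member of $\cH$ within total variation distance $(3+\zeta)\OPT+\alpha$ of $P$, for any constant $\zeta>0$. For $\delta\le\min\{\ve^2,1/d\}$ it uses
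\[
O\left(\frac{d}{\alpha^2}+\frac{d\log(1/\delta)}{\alpha\ve}\right)
\]
samples, and this is optimal up to a constant factor. Earlier bounds with an additive cost of privacy required a finite or locally small cover, which even simple classes lack.

We also show that a small cover can be \emph{learned} privately. This gives one estimator that is instance optimal for every functional of the distribution at once, up to a factor $O(d\log(n/\delta))$ in the sample size. Both results rest on a new selection mechanism for infinite classes, whose privacy follows from the sunflower lemma.
\end{abstract}

\section{Introduction}

In \emph{hypothesis selection} we receive samples from an unknown distribution $P$ and must choose a member of a class $\cH$ that is nearly as close to $P$ as the best one. The classical theory has two basic theorems~\cite{Yat85,DL01}. For a class of $m$ hypotheses, $O(\log m/\alpha^2)$ samples suffice to reach error $3\OPT+\alpha$, where $\OPT=\inf_{f\in\cH}\tv(P,f)$. For an infinite class, $\log m$ can be replaced by the VC dimension $d$ of the Scheff\'e sets $\{x:f(x)>h(x)\}$, $f,h\in\cH$. The second theorem is what makes the method general, since it needs no bounds on parameters, no smoothness and no identifiability.

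Bun, Kamath, Steinke, and Wu~\cite{BKSW19} proved a differentially private version of the first theorem. Privacy adds only $O(\log m/(\alpha\ve))$ samples. They also gave a partial version of the second, for classes that have a \emph{locally small} cover, meaning one with few elements near any given distribution. This requirement is restrictive. The distributions on $\mathbb N$ with two atoms already violate it, because infinitely many of them lie within $3\alpha$ of a point mass and are $3\alpha$ apart from each other. Histograms and mixtures violate it for the same reason.

Recently, Afzali et al.~\cite{AAB26} proved that every learnable class is privately learnable. For VC dimension $d$, their agnostic reduction needs about $d^2\log(1/\delta)/(\alpha^4\ve)$ samples. This leaves the quantitative question open: does the VC dimension control the cost of privacy in the way that $\log m$ does for finite classes? In binary classification it does not, as thresholds have VC dimension one and cannot be learned privately~\cite{ALMM19}.

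\subsection{Results}

For density estimation it does. We state our bounds using the \emph{pseudo-dimension} of $\cH$, which is at most the VC dimension of the Scheff\'e sets (Lemma~\ref{lem:patterns}). Throughout, $0<\ve\le1$ and $0<\delta\le\ve/2$.

\begin{theorem}\label{thm:tv}
Let $\cH$ be a class of densities of pseudo-dimension at most $d$, and let $\zeta\in(0,1]$. There is an $(\ve,\delta)$-differentially private algorithm that, given $n$ samples from any distribution $P$, outputs $\hat H\in\cH$ such that $\tv(P,\hat H)\le(3+\zeta)\OPT+\alpha$ with probability at least $9/10$, provided that
\[
n\ge C\,\frac{d}{\alpha^2}+C_\zeta\,\frac{d\log(d/\delta)}{\alpha\ve}.
\]
Here $C$ is an absolute constant and $C_\zeta=O(\zeta^{-1}\log^2(2/\zeta))$.
\end{theorem}

The algorithm does not need to know $\OPT$. The first term is the non-private sample complexity, so privacy costs only a constant factor whenever $\ve\ge\alpha\log(d/\delta)$. No algorithm that outputs a member of $\cH$ can beat the factor $3$~\cite{BKM19}. Some $\delta>0$ is necessary, by the packing bound of~\cite{BKSW19}. The sample size is also optimal.

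\begin{theorem}\label{thm:lower}
For every $d\ge2$ there is a class whose Scheff\'e sets have VC dimension at most $d$ such that, for all $\alpha$ below an absolute constant, every $(\ve,\delta)$-differentially private algorithm that learns its members to error $\alpha$ with probability $9/10$ needs
$\Omega\big(\frac d{\alpha^2}+\frac{d\log(\ve/\delta)}{\alpha\ve}\big)$ samples.
\end{theorem}

The two bounds agree up to a constant factor when $\delta\le\min\{\ve^2,1/d\}$, for example when $\delta\le1/n^2$.

Many classes can be learned faster than $1/\alpha^2$, and often one wants only some feature of $P$. Our second algorithm covers these cases. It measures error by
\[
\De(P,Q)=\int\min\left\{\ve|p-q|,\ \frac{(p-q)^2}{p+q}\right\},
\]
where $p,q$ are densities of $P,Q$ with respect to any common measure. Up to constants, $1/\De(P,Q)$ is the number of samples needed to distinguish $P$ from $Q$ privately~\cite{CKM19,ADH24}.

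\begin{theorem}\label{thm:div}
Let $\cH$ have pseudo-dimension at most $d$. There is an $(\ve,\delta)$-differentially private algorithm that, given $n$ samples from any distribution $P$, outputs $\hat H\in\cH$ such that, with probability at least $9/10$,
\[
\De(P,\hat H)\le C\left(\inf_{f\in\cH}\De(P,f)+\frac{d\log(n/\delta)}{n}\right).
\]
\end{theorem}

The rate is optimal when $\delta\le\min\{\ve^2,1/n\}$ and it is smaller than the trivial bound $2\ve$ (Section~\ref{sec:lower}). For $\ve=1$ the divergence is equivalent to the squared Hellinger distance, and we recover the non-private rate $d\log n/n$ of $\rho$-estimators~\cite{BBS17} with $\log(n/\delta)$ in place of $\log n$.

The theorem implies that $\hat H$ can be used to answer any question about $P$. Let $\theta$ map $\cH$ to a metric space. Let $R_m(P,\theta)$ be the infimum of those $a$ with the following property: for each $Q\in\cH$, some $(\ve,\delta)$-differentially private estimator with $m$ samples estimates $\theta$ to within $a$, with probability $2/3$, both under $P$ and under $Q$. The estimator may be tailored to $P$, $Q$ and $\theta$. This is the local minimax benchmark of~\cite{MSU22,ADH24}, and it is at most the private minimax error.

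\begin{corollary}\label{cor:instance}
Let $P\in\cH$ and $n\ge Cmd\log(n/\delta)$. With probability at least $9/10$, the output of Theorem~\ref{thm:div} satisfies
$\operatorname{dist}(\theta(\hat H),\theta(P))\le2R_m(P,\theta)$
simultaneously for all $\theta$.
\end{corollary}

Thus, in every model of bounded dimension, two-point tests determine the private error for every functional at every distribution, up to a logarithmic factor in the sample size. Section~\ref{sec:apps} applies the theorems to exponential families, piecewise polynomials on the line, uniform distributions and mixtures.

Our algorithms are not computationally efficient. Also, Theorem~\ref{thm:lower} concerns the worst class of a given dimension. For a class with a locally small cover, the dependence on $\delta$ in~\cite{BKSW19} can be better than ours.

\subsection{Techniques}

Identify a density with the region under its graph, and scatter public random points over the space. Each hypothesis becomes a finite set of points from an infinite universe. The exponential mechanism cannot select among these sets, because infinitely many of them may fit the data equally well.

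We make use of this abundance. Many sets of bounded size contain a sunflower, and if every set in a large sunflower fits the data, then the petals are irrelevant. We therefore score the core as highly as the sets themselves, and keep only those sets that score strictly better than all their subsets. The sunflower lemma bounds the number of such \emph{minimal} sets. The family of minimal sets depends on the data. However, a set that loses minimality after one record changes has a proper subset with almost the same score. A penalty factor of about $\delta$ per point makes all such sets unlikely.

Each released point then costs about $\log(1/\delta)/\ve$ in score, so we can afford only $O(d)$ points per round. We place them in the region where a hypothesis differs from the current estimate. An $\eta$-net argument shows that they reduce the excess error by a constant factor. Early rounds need little accuracy, so their privacy budgets form a geometric series, and the total cost is that of the last round. This gives Theorem~\ref{thm:tv}.

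For Theorem~\ref{thm:div} we use the same rounds to build a function of mass $O(\sqrt n)$ that dominates the best hypothesis almost everywhere but on a set of small mass. The class truncated at this function has a cover of size $n^{O(d)}$, and we select from that cover.

\subsection{Related Work}

Locally small covers were used for Gaussians in~\cite{AAK21}. The reductions from robustness to privacy in~\cite{HKMN23,AUZ23} need volume bounds in a finite-dimensional parameter space. Separate arguments treat histograms on finite domains~\cite{DHS15} and Gaussian mixtures~\cite{AAL24,AMN24}. Ben-David et al.~\cite{BBC23} learn VC classes from $\tilde O(d/\alpha)$ \emph{public} samples and $\tilde O(d^2d^*/(\alpha^3\ve))$ private ones, where $d^*$ is the dual VC dimension. Their guarantee is pure privacy for the private samples.

The work closest to Theorem~\ref{thm:div} is that of Asi et al.~\cite{ADH24}. They combine clipped tests~\cite{CKM19} with Birg\'e's method to obtain instance-optimal estimators under pure privacy, with bounds that involve covering numbers. Our final selection step and the deduction of Corollary~\ref{cor:instance} follow that approach. What is new is the private construction of the cover.

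Shared random points under a graph are the Poisson coupling of~\cite{AS19}. Correlated sampling was used for privacy in~\cite{GKM21,AAB26}. Running the exponential mechanism on a data-dependent family goes back to~\cite{BNS13,GKM20}, where each record supports boundedly many candidates. Our score resembles the notion of irreducibility in~\cite{GGKM21}, and replacing a sunflower by its core is a standard combinatorial step.

\subsection{Organization}

Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:sunflower} the selection mechanism. Sections~\ref{sec:first} and~\ref{sec:second} prove Theorems~\ref{thm:tv} and~\ref{thm:div}. Section~\ref{sec:lower} proves the lower bounds and Corollary~\ref{cor:instance}. Applications and open questions follow.

\section{Preliminaries}\label{sec:prelim}

Hypotheses are probability densities with respect to a $\sigma$-finite measure $\mu$ on a standard Borel space $\cX$. We use the same letter for a density and its distribution. The distribution $P$ is arbitrary. We may assume that $\cH$ is countable, since passing to an $L_1$-dense subclass does not change the infima in our theorems or increase the dimension. Datasets are $D\in\cX^n$ with $n\ge2$, and $\E_D$ is the empirical average. We prove the upper bounds with failure probability $O(\beta)$, for $\beta\in(0,1/2]$, and with $d\ge1$ replaced by
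\[
d_\beta=d+\log(1/\beta).
\]

Let $\Omega=\cX\times[0,\infty)$, and let $\lambda$ be the product of $\mu$ and Lebesgue measure. Write $S_f=\{(x,u)\in\Omega:u<f(x)\}$. With $\oplus$ denoting symmetric difference, $\lambda(S_f\oplus S_h)=2\tv(f,h)$.

\begin{definition}
The \emph{pseudo-dimension} of $\cH$ is the VC dimension of $\{S_f:f\in\cH\}$.
\end{definition}

\begin{lemma}\label{lem:patterns}
The pseudo-dimension is at most the VC dimension of the Scheff\'e sets. If it is at most $d$, then any $N$ conditions of the form $f(x_j)>u_j$ or $f(x_j)\ge u_j$ take at most $\sum_{i\le d}\binom Ni$ truth patterns as $f$ ranges over $\cH$.
\end{lemma}
\begin{proof}
Suppose the points $(x_j,u_j)$ are shattered, and $f_I$ picks out the index set $I$. Then $f_I(x_j)>f_{I^c}(x_j)$ exactly when $j\in I$, so the Scheff\'e sets shatter the $x_j$. For the second claim, discard conditions that always hold and choose one hypothesis per pattern. Lowering $u_j$ slightly turns each weak inequality into an equivalent strict one for these finitely many hypotheses. Now apply the Sauer--Shelah lemma.
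\end{proof}

\begin{definition}[\cite{DMNS06}]
An algorithm $\cA$ is \emph{$(\ve,\delta)$-differentially private} if $\Pr[\cA(D)\in E]\le e^\ve\Pr[\cA(D')\in E]+\delta$ for all events $E$ and all $D,D'$ that differ in one record.
\end{definition}

Privacy parameters add under adaptive composition. A \emph{loss} is a map $L:\cH\times\cX^n\to[0,\infty)$ that changes by at most $1$ when one record changes. On a finite set $\cC$, the exponential mechanism~\cite{MT07} is $(\ve,0)$-private, and with probability $1-\beta$ it comes within $2\log(|\cC|/\beta)/\ve$ of the least loss. We also use two classical results.

\begin{theorem}\label{thm:vc}
Let a countable family of sets have VC dimension at most $d$, and let $Q$ be a probability measure and $\eta\in(0,1/2)$.
\begin{enumerate}
\item[(a)] With probability $1-\beta$, the empirical frequencies of all the sets in $n$ samples from $Q$ are within $O(\sqrt{d_\beta/n})$ of their probabilities~\cite{Tal94}.
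\item[(b)] With probability $1-\beta$, a sample of size $Cd_\beta\log(1/\eta)/\eta$ meets every set of probability more than $\eta$~\cite{BEHW89}.
\item[(c)] Some subfamily of at most $e(d+1)(2e/\eta)^d$ sets approximates every set to within $\eta$ in the metric $Q(A\oplus A')$~\cite{Hau95}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sunflower lemma~\cite{ER60}]\label{thm:er}
Among more than $s!\,M^s$ distinct sets of size $s$, there are $M+1$ whose pairwise intersections are all equal.
\end{theorem}

\section{Selection via Sunflowers}\label{sec:sunflower}

\subsection{The Mechanism}

The following theorem needs no bound on the size or the dimension of $\cH$.

\begin{theorem}\label{thm:sunflower}
Fix a countable set $U$, a set $U_f\subseteq U$ for each $f\in\cH$, an integer $M\ge1$ and a loss $L$. There is an $(\ve,\delta)$-differentially private algorithm that outputs a set $Y\subseteq U$ with the following guarantee. Let $D$ be any dataset and let $f_0\in\cH$ satisfy $|U_{f_0}|\le M$. With probability at least $1-\beta$, for every $R\subseteq U$ with $|R|\le M$ there is an $f\in\cH$ such that $U_f\cap R\subseteq Y\subseteq U_f$ and
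\[
L(f,D)\le L(f_0,D)+1+\frac2\ve\left(M\log\frac{24M^2}\delta+\log\frac3{\ve\beta}\right).
\]
\end{theorem}

In words, on any small test set $R$, the output is indistinguishable from a nearly optimal hypothesis.

Rounding $L$ up preserves its sensitivity and accounts for the term $1$, so assume that $L$ takes integer values. Extend it to sets $Y\subseteq U$ with $|Y|\le M$ by
\[
L(Y,D)=\sup_{R\subseteq U,\ |R|\le M}\ \inf\{L(f,D):U_f\cap R\subseteq Y\subseteq U_f\},
\]
where $\inf\emptyset=\infty$. Whether $L(Y,D)$ is finite does not depend on $D$. When finite, it is an integer that changes by at most $1$ between neighboring datasets.

Call $Y$ \emph{minimal} for $D$ if $L(Y,D)$ is finite and every proper subset of $Y$ has strictly larger loss. Let $\cI(D)$ be the family of minimal sets. Every set of finite loss contains a minimal set whose loss is no larger.

\medskip\noindent\textbf{Algorithm.} If no set has finite loss, output $\emptyset$. Otherwise put $\omega=\delta/(24M^2)$ and output $Y\in\cI(D)$ with probability proportional to
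\[
w_D(Y)=\omega^{|Y|}\exp(-\ve L(Y,D)/2).
\]

The first case does not depend on the data, and it cannot occur if some $|U_{f_0}|\le M$. We consider the second case from now on.

\begin{lemma}[Counting]\label{lem:count}
For any set $Y_0$ and integers $s,t\ge0$, at most $M^{2s}$ sets $Y\in\cI(D)$ satisfy $Y\supseteq Y_0$, $|Y\setminus Y_0|=s$ and $L(Y,D)=t$.
\end{lemma}
\begin{proof}
We may assume $1\le s\le M$, so that $s!\,M^s\le M^{2s}$. Suppose there are more such sets. Theorem~\ref{thm:er}, applied to the sets $Y\setminus Y_0$, gives $Y_1,\dots,Y_{M+1}$ with a common pairwise intersection $K$. They are distinct and of equal size, so $K$ is a proper subset of each.

Let $|R|\le M$. The $M+1$ sets $Y_j\setminus K$ are disjoint, so $R$ misses one of them. For this $j$ there is an $f$ of loss at most $t$ with $U_f\cap R\subseteq Y_j\subseteq U_f$. Since $Y_j\cap R\subseteq K$, we also have $U_f\cap R\subseteq K\subseteq U_f$. Hence $L(K,D)\le t$, which contradicts the minimality of $Y_1$.
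\end{proof}

Taking $Y_0=\emptyset$, the minimal sets of loss at least $\tau$ have total weight at most
\begin{equation}\label{eq:tail}
\sum_{t\ge\tau}e^{-\ve t/2}\sum_{s\ge0}(\delta/24)^s\le\frac3\ve\,e^{-\ve\tau/2}.
\end{equation}
In particular, the algorithm is well defined.

\begin{lemma}[Privacy]
The algorithm is $(\ve,\delta)$-differentially private.
\end{lemma}
\begin{proof}
Let $D,D'$ be neighbors and let $Y\in\cI(D)\setminus\cI(D')$. Some proper subset $Y'$ of $Y$ has $L(Y',D')\le L(Y,D')$, and so $L(Y',D)\le L(Y,D)+2$. Choose $Y_0\subseteq Y'$ in $\cI(D)$ with $L(Y_0,D)\le L(Y',D)$. Since $Y$ is minimal for $D$,
\[
L(Y_0,D)-L(Y,D)\in\{1,2\}.
\]
Thus $w_D(Y)\le e\,\omega^{s}w_D(Y_0)$, where $s=|Y\setminus Y_0|\ge1$. By Lemma~\ref{lem:count}, at most $2M^{2s}$ sets $Y$ are assigned to a given pair $(Y_0,s)$. Therefore
\[
w_D\big(\cI(D)\setminus\cI(D')\big)\le w_D(\cI(D))\cdot2e\sum_{s\ge1}(\delta/24)^s\le\frac\delta4\,w_D(\cI(D)).
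\]
The same holds with $D$ and $D'$ exchanged.

Let $\pi$ and $\pi'$ be the two output distributions conditioned on $\cI(D)\cap\cI(D')$. Each is within $\delta/4$ of its unconditioned version in total variation. On the common family the weights agree up to a factor $e^{\ve/2}$, so $\pi\le e^\ve\pi'$. For any event $E$ we conclude that
\[
\Pr_D[E]\le e^\ve\pi'(E)+\frac\delta4\le e^\ve\Pr_{D'}[E]+\frac{(1+e)\delta}4.\qedhere
\]
\end{proof}

\begin{lemma}[Utility]
The algorithm has the guarantee stated in Theorem~\ref{thm:sunflower}.
\end{lemma}
\begin{proof}
For the set $Y=U_{f_0}$, the hypothesis $f_0$ is admissible for every $R$. So $L(U_{f_0},D)\le L(f_0,D)$, and some minimal set has weight at least $\omega^Me^{-\ve L(f_0,D)/2}$. By~\eqref{eq:tail}, the output has loss at least $L(f_0,D)+T$ with probability at most $3\omega^{-M}e^{-\ve T/2}/\ve$. Choose $T$ to make this equal to $\beta$, and unwind the definition of $L(Y,D)$.
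\end{proof}

\subsection{From Sets to Densities}

We now take $U$ to be a public random subset of $\Omega$. This is where the dimension enters.

\begin{lemma}[One round]\label{lem:round}
Let $(A_f)_{f\in\cH}$ be subsets of $\Omega$ of finite measure that form a family of VC dimension at most $d$. Let $L$ be a loss, $r>0$ and $\eta\in(0,1/2)$. There is an $(\ve,\delta)$-differentially private algorithm that outputs $g\in\cH$ with the following guarantee. Fix $D$, $f_0\in\cH$ and $B\subseteq\Omega$ with $\lambda(A_{f_0})\le r$ and $\lambda(B)\le r$. With probability at least $1-\beta$ there is an $f\in\cH$ such that
\begin{enumerate}
\item[(a)] $L(f,D)\le L(f_0,D)+O(M\log(M/\delta)/\ve)$, where $M=\Theta(d_\beta\log(1/\eta)/\eta)$;
\item[(b)] $\lambda\big((A_f\cap B)\setminus A_g\big)\le\eta r$;
\item[(c)] $\lambda(A_g\oplus B)\le\lambda(A_f\oplus B)+3\eta r$.
\end{enumerate}
\end{lemma}

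The algorithm is not told $f_0$ or $B$. They may depend on $D$, but not on the algorithm's random choices.

\begin{proof}
Let $M=\lceil Cd_\beta\log(1/\eta)/\eta\rceil$ for a large constant $C$. Draw a Poisson process $U$ on $\Omega$ with intensity $\frac M{2r}\lambda$. Run the algorithm of Theorem~\ref{thm:sunflower} with $U_f=U\cap A_f$ to obtain $Y$. Among the hypotheses $g$ with $Y\subseteq A_g$, output the first for which $\lambda(A_g)$ is within $\eta r$ of the infimum. If there is none, output a fixed hypothesis. This is private for each fixed $U$, and hence private.

Choose $B'\supseteq B$ of measure exactly $r$. By Poisson tail bounds, with probability $1-\beta/4$ we have $|U\cap A_{f_0}|\le M$ and $M/4\le|U\cap B'|\le M$. Given their number, the points in $B'$ are independent and uniform. The sets $(A_f\cap B)\setminus A_g$, for $f,g\in\cH$, have VC dimension $O(d)$. By Theorem~\ref{thm:vc}(b), except with a further probability $\beta/4$, the process $U$ meets every such set of measure more than $\eta r$.

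Apply Theorem~\ref{thm:sunflower} with failure probability $\beta/2$ and $R=U\cap B$. It gives an $f$ that satisfies (a), because $\delta\le\ve$ and $M\ge\log(1/\beta)$. It also gives
\[
U\cap A_f\cap B\subseteq Y\subseteq A_f.
\]
Since $Y\subseteq A_g$, the process misses $(A_f\cap B)\setminus A_g$, which proves (b). Since $f$ was a candidate for the output, $\lambda(A_g)\le\lambda(A_f)+\eta r$. Together with (b) and the identity $\lambda(A\oplus B)=\lambda(A)+\lambda(B)-2\lambda(A\cap B)$, this proves (c).
\end{proof}

\paragraph{The schedule.} Both of our methods run rounds numbered downward to $0$. \emph{Round $i$} is Lemma~\ref{lem:round} with $\eta=\zeta/27$ and with $\ve,\delta,\beta$ each multiplied by $2^{-i-2}$. Together the rounds are $(\ve/2,\delta/2)$-private and fail with probability at most $\beta/2$. Put
\begin{equation}\label{eq:rho}
\rho=C_\zeta\,\frac{d_\beta\log(d_\beta/\delta)}{\ve n}.
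\end{equation}
Relative to round $0$, round $i$ increases each of $M$ and $\log(M/\delta)$ by a factor $O(i+1)$, and it increases $1/\ve$ by $2^i$. Since $(i+1)^22^i=O(4^i)$, we can choose $C_\zeta=O(\zeta^{-1}\log^2(2/\zeta))$ so that in round $i$ conclusion (a) reads
\begin{equation}\label{eq:slack}
L(f,D)\le L(f_0,D)+4^i\rho n.
\end{equation}
We also take $C_\zeta$ large enough that $\rho\ge2\log(4/\beta)/(\ve n)\ge1/n$. Each round is analyzed conditionally on the outputs of the earlier ones.

\section{A First Method: Selection in Total Variation}\label{sec:first}

We use the minimum distance score of~\cite{MS08,AAK21}. Let $s_{f,h}=\operatorname{sign}(f-h)$ and
\[
\Lambda(f)=\frac1n\left\lceil\frac n2\sup_{h\in\cH}\big|\E_fs_{f,h}-\E_Ds_{f,h}\big|\right\rceil.
\]
Then $n\Lambda$ is a loss. Since $2\tv(f,h)=\E_fs_{f,h}-\E_hs_{f,h}$ and $s_{h,f}=-s_{f,h}$, every dataset satisfies
\begin{equation}\label{eq:pair}
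\tv(f,h)\le\Lambda(f)+\Lambda(h)\qquad\text{for all }f,h\in\cH.
\end{equation}
Let $\hat f$ minimize $\Lambda$, and let $\ell=\Lambda(\hat f)$. By~\eqref{eq:pair}, the non-private estimator $\hat f$ is within $2\Lambda(h)$ of every $h$. The following algorithm nearly matches this.

\medskip\noindent\textbf{Algorithm.}
\begin{enumerate}
\item Release $\tilde\ell=\max\{0,\ \ell+\rho+\operatorname{Lap}(2/(\ve n))\}$.
\item Let $J\ge0$ be the least integer with $4^J\rho\ge1$, and let $g_J$ be a fixed hypothesis.
\item For $i=J-1,\dots,0$, let $g_i$ be the output of round $i$ with loss $n\Lambda$, sets $A_f=S_f\oplus S_{g_{i+1}}$ and radius $r_i=18(\tilde\ell+4^i\rho)$.
\item Output $\hat H=g_0$.
\end{enumerate}
Step 1 is $(\ve/2,0)$-private, so the algorithm is $(\ve,\delta)$-private. A symmetric difference with a fixed set does not change the VC dimension, so Lemma~\ref{lem:round} applies.

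\begin{proposition}\label{prop:first}
For every dataset $D$ and every $h\in\cH$, with probability at least $1-\beta$,
\[
\tv(\hat H,h)\le(2+\zeta)\Lambda(h)+4\rho.
\]
\end{proposition}
\begin{proof}
With probability $1-\beta/4$ we have $\ell\le\tilde\ell\le\ell+2\rho$. Condition on this.

Suppose first that $\Lambda(h)\le3\ell$. We show by downward induction that, as long as the rounds succeed,
\begin{equation}\label{eq:ind}
\tv(g_i,h)\le\Lambda(h)+\ell+\zeta\tilde\ell+2\cdot4^i\rho.
\end{equation}
This is trivial for $i=J$. If it holds for $i+1$, then $\tv(g_{i+1},h)\le5\tilde\ell+8\cdot4^i\rho$. By~\eqref{eq:pair}, $\tv(h,\hat f)\le4\ell$, so $\tv(g_{i+1},\hat f)\le9\tilde\ell+8\cdot4^i\rho$. Hence both $A_h$ and $A_{\hat f}$ have measure at most $r_i$.

Apply Lemma~\ref{lem:round} with $f_0=\hat f$ and $B=A_h$. By~\eqref{eq:slack}, the resulting $f$ has $\Lambda(f)\le\ell+4^i\rho$. Note that $A_f\oplus A_h=S_f\oplus S_h$. So conclusion (c) and~\eqref{eq:pair} give
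\[
\tv(g_i,h)\le\tv(f,h)+\tfrac32\eta r_i\le\Lambda(h)+\ell+4^i\rho+\zeta(\tilde\ell+4^i\rho),
\]
which implies~\eqref{eq:ind}. At $i=0$ we obtain $\tv(\hat H,h)\le\Lambda(h)+(1+\zeta)\ell+4\rho$. This suffices because $\ell\le\Lambda(h)$.

Now suppose that $\Lambda(h)>3\ell$. The first case applies to $\hat f$ and gives $\tv(\hat H,\hat f)\le(2+\zeta)\ell+4\rho$. By~\eqref{eq:pair},
\[
\tv(\hat H,h)\le(3+\zeta)\ell+\Lambda(h)+4\rho\le(2+\zeta)\Lambda(h)+4\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
Fix $h\in\cH$ with $\tv(P,h)\le\OPT+1/n$. By Lemma~\ref{lem:patterns}, the families $\{f>h\}$ and $\{f\ge h\}$, for $f\in\cH$, have VC dimension at most $d$. By Theorem~\ref{thm:vc}(a), with probability $1-\beta$ we have $\Lambda(h)\le\OPT+O(\sqrt{d_\beta/n})$. Proposition~\ref{prop:first} and the triangle inequality now give, with probability $1-2\beta$,
\[
\tv(P,\hat H)\le(3+\zeta)\OPT+O\big(\sqrt{d_\beta/n}\big)+4\rho.
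\]
Take $\beta=1/20$ and substitute~\eqref{eq:rho}.
\end{proof}

\section{An Advanced Method: Learning a Cover}\label{sec:second}

In this section we take $\zeta=1$ in the schedule. We may assume $d_\beta\le n$, since otherwise the claims are trivial. Then $\ve\rho=O(d_\beta\log(n/\delta)/n)$.

\subsection{Pairwise Comparisons}

For densities $f,h$, let $\psi_{f,h}$ be $(f-h)/(f+h)$ clipped to $[-\ve,\ve]$, with $0/0=0$. Directly from the definitions,
\begin{equation}\label{eq:psi}
\int(f+h)\psi_{f,h}^2\le\int(f-h)\psi_{f,h}=\De(f,h)\le2\ve\,\tv(f,h).
\end{equation}
Where $h>2f$, the integrand of $\De(f,h)$ is at least $\ve(h-f)/3$. Hence
\begin{equation}\label{eq:double}
\int(h-2f)_+\le3\De(f,h)/\ve.
\end{equation}

\begin{lemma}\label{lem:change}
For all distributions $P,Q$ and all measurable $\psi$ with $|\psi|\le\ve$,
\[
\int|\psi|\,|p-q|\le8\De(P,Q)+\tfrac18\E_Q\psi^2.
\]
Moreover, $\De(P,Q)\le10\big(\De(P,V)+\De(V,Q)\big)$ for every distribution $V$.
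\end{lemma}
\begin{proof}
Let $\varphi$ be the integrand of $\De(P,Q)$. Where $|p-q|\ge\ve(p+q)/2$, we have $|\psi||p-q|\le2\varphi$. Elsewhere $p\le3q$ and $\varphi=(p-q)^2/(p+q)$. There the AM--GM inequality gives
\[
|\psi||p-q|\le8\varphi+(p+q)\psi^2/32\le8\varphi+q\psi^2/8.
\]
For the second claim take $\psi=\psi_{p,q}$ and use $|p-q|\le|v-p|+|v-q|$. The first claim and~\eqref{eq:psi} give $\De(P,Q)\le8\De(V,P)+8\De(V,Q)+\De(P,Q)/8$.
\end{proof}

As in $\rho$-estimation~\cite{BBS17}, we score a hypothesis by the strongest evidence against it:
\[
t(f,h)=\E_D\psi_{f,h}-\tfrac12(\E_f\psi_{f,h}+\E_h\psi_{f,h}),\qquad\Gamma(h)=\sup_{f\in\cH}t(f,h).
\]
Since $t(h,h)=0$ and $|\psi_{f,h}|\le\ve$, the function $n\Gamma/(2\ve)$ is a loss. Also $t(h,f)=-t(f,h)$.

\begin{lemma}\label{lem:gamma}
There is a constant $C_0$ such that the following holds. Fix $h\in\cH$ and put $a_h=\De(P,h)+d_\beta\log n/n$. With probability at least $1-\beta$ over $D\sim P^n$, every $f\in\cH$ satisfies
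\[
\De(f,h)\le4\big(\Gamma(f)-\Gamma(h)\big)+C_0a_h.
\]
\end{lemma}
\begin{proof}
Let $\psi$ range over the functions $\psi_{f,h}$, and let $\kappa=1/9$. We first show that, with probability $1-\beta$,
\begin{equation}\label{eq:conc}
Z:=\sup_\psi\big[\E_D\psi-\E_P\psi-\kappa\E_P\psi^2\big]=O(d_\beta\log n/n).
\end{equation}
We use offset symmetrization (see~\cite{LRS15}). With $v=\psi+\kappa\psi^2/2$, the bracket equals $(\E_D-\E_P)v-\frac\kappa2(\E_D+\E_P)\psi^2$. Introduce an independent sample $(X'_j)$ and random signs $(\sigma_j)$. For $\gamma=\kappa/8$, Jensen's inequality gives
\[
\E e^{\gamma nZ}\le\E\sup_\psi\exp\Big(\gamma\sum_{j=1}^n\Big[\sigma_j\big(v(X_j)-v(X'_j)\big)-\frac\kappa2\big(\psi(X_j)^2+\psi(X'_j)^2\big)\Big]\Big).
\]
Fix both samples, and round the values of $\psi$ down to multiples of $1/n$. This changes the exponent by $O(1)$. Because $\psi_{f,h}(x)$ is nondecreasing in $f(x)$, Lemma~\ref{lem:patterns} shows that there are only $n^{O(d)}$ rounded vectors. For each of them, $|v|\le2|\psi|$, so the average over the signs is at most
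\[
\exp\Big(\big(4\gamma^2-\gamma\kappa/2\big)\sum_j\big(\psi(X_j)^2+\psi(X'_j)^2\big)\Big)=1.
\]
Thus $\E e^{\gamma nZ}\le n^{O(d)}$, and Markov's inequality proves~\eqref{eq:conc}.

Now fix $f$, and write $\psi=\psi_{f,h}$ and $\Delta=\De(f,h)$. Lemma~\ref{lem:change} and~\eqref{eq:psi} give
\[
\E_P\psi-\E_h\psi\le8\De(P,h)+\tfrac18\Delta,\qquad\E_P\psi^2\le8\De(P,h)+\tfrac98\Delta.
\]
Combining these with~\eqref{eq:conc},
\[
t(f,h)=(\E_D-\E_P)\psi+(\E_P-\E_h)\psi-\tfrac12\Delta\le-\tfrac14\Delta+O(a_h).
\]
This holds for all $f$, so $\Gamma(h)=O(a_h)$. Also $\Gamma(f)\ge-t(f,h)\ge\frac14\Delta-O(a_h)$. Subtracting proves the lemma.
\end{proof}

\subsection{Constructing the Cover}

\begin{proposition}\label{prop:cover}
There is an $(\ve,\delta)$-differentially private algorithm that outputs a set $\cC\subseteq\cH$ of size $n^{O(d)}$ with the following guarantee. For every $P$ and every $h\in\cH$, with probability at least $1-2\beta$,
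\[
\min_{g\in\cC}\tv(g,h)=O\left(\frac{\De(P,h)}\ve+\frac{d_\beta\log(n/\delta)}{\ve n}\right).
\]
\end{proposition}

When $P=h$, this error decays like $1/n$ up to a logarithm. It can therefore be far smaller than the error of any single estimate.

\begin{proof}
Let $J=\lceil\log_4n\rceil$, $\nu_J=0$ and $r_i=384\cdot4^i\rho$. For $i=J-1,\dots,0$, let $g_i$ be the output of round $i$ with loss $n\Gamma/(2\ve)$, radius $r_i$ and sets $A_f=S_f\setminus S_{\nu_{i+1}}$. Then put
\[
\nu_i=2\max\{\nu_{i+1},g_i\}.
\]
The function $\nu=\nu_0$ has integral at most $2^{J+1}\le4\sqrt n$. Apply Theorem~\ref{thm:vc}(c) to the sets $S_f\cap S_\nu$ under the uniform distribution on $S_\nu$. This gives a set $\cC\subseteq\cH$ of size $n^{O(d)}$ such that every $f\in\cH$ has some $g\in\cC$ with $\|\min\{f,\nu\}-\min\{g,\nu\}\|_1\le1/n$. Output $\cC$. It is a function of the outputs of the rounds, so it is private.

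Condition on the event of Lemma~\ref{lem:gamma}. Let $z_i=\int(h-\nu_i)_+$ and $b=48C_0a_h/\ve$. We claim that $z_i\le\max\{r_{i-1},b\}$ as long as the rounds succeed. This holds for $i=J$, because $\rho\ge1/n$. Suppose it holds for $i+1$. If $r_i<b$, then $z_i\le z_{i+1}\le b$.

Otherwise $\lambda(A_h)=z_{i+1}\le r_i$, and we apply Lemma~\ref{lem:round} with $f_0=h$ and $B=A_h$. By~\eqref{eq:slack}, the resulting $f$ has $\Gamma(f)-\Gamma(h)\le2\ve4^i\rho$. Lemma~\ref{lem:gamma} and~\eqref{eq:double} give
\[
\int(h-2f)_+\le24\cdot4^i\rho+\frac{3C_0a_h}\ve=\frac{r_i+b}{16}\le\frac{r_i}8.
\]
Pointwise,
\[
(h-\nu_i)_+\le(h-2f)_++2\big(\min\{f,h\}-\max\{\nu_{i+1},g_i\}\big)_+.
\]
The last term integrates to $2\lambda((A_f\cap A_h)\setminus A_{g_i})$, which is at most $2r_i/27$ by conclusion (b). So $z_i\le r_i/4=r_{i-1}$, proving the claim.

Finally, let $g\in\cC$ be the element that corresponds to $h$. Then
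\[
\tv(g,h)=\int(h-g)_+\le z_0+\frac1n\le\max\{96\rho,b\}+\frac1n.\qedhere
\]
\end{proof}

\subsection{Selecting from the Cover}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
It suffices to treat $2n$ samples. Construct $\cC$ from the first $n$. On the other $n$, run the exponential mechanism over $\cC$ with loss $n\Gamma/(2\ve)$, and output the result $\hat H$. Each record is used by only one of the two steps, so the algorithm is $(\ve,\delta)$-private.

Choose $h$ with $\De(P,h)$ within $1/n$ of the infimum. Let $a=\De(P,h)+d_\beta\log(n/\delta)/n$, and let $g$ be the element of $\cC$ closest to $h$. By Proposition~\ref{prop:cover} and~\eqref{eq:psi}, $\De(g,h)=O(a)$. By Lemma~\ref{lem:change}, $\De(P,g)=O(a)$. The exponential mechanism ensures
\[
\Gamma(\hat H)\le\Gamma(g)+4\log(|\cC|/\beta)/n=\Gamma(g)+O(a).
\]
Since $g$ is independent of the second half of the sample, Lemma~\ref{lem:gamma} applies with $g$ in place of $h$. It gives $\De(\hat H,g)=O(a)$. Lemma~\ref{lem:change} then gives $\De(P,\hat H)=O(a)$. The total failure probability is at most $4\beta$, and we take $\beta=1/40$.
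\end{proof}

\section{Lower Bounds and Instance Optimality}\label{sec:lower}

\subsection{Sparse Distributions}

We use the standard argument for private histograms. A similar bound for Gaussian mixtures appears in~\cite{AMN24}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take the class of distributions on $\{0,1,2,\dots\}$ with at most $d$ atoms. Its Scheff\'e sets have at most $d$ elements. It contains all distributions on $d$ fixed points, so $\Omega(d/\alpha^2)$ samples are needed even without privacy.

Let $\alpha\le1/10$, $k=d-1$ and $w=10\alpha/k$. Choose $y_1,\dots,y_k$ independently and uniformly from disjoint blocks of $N$ positive integers. Let $P$ give mass $w$ to each $y_j$ and the remaining mass to $0$. Suppose that
\begin{equation}\label{eq:small}
n\le\frac{k}{20\alpha\ve}\log\Big(1+\frac\ve{20\delta}\Big).
\end{equation}
Say that the output $\hat H$ \emph{finds} $j$ if $\hat H(y_j)\ge w/2$.

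Replace every occurrence of $y_j$ in the dataset by $0$. The new dataset is independent of $y_j$, and any output has at most $2/w$ atoms of mass at least $w/2$. So on the new dataset $j$ is found with probability at most $2/(wN)$. With probability at least $1/2$, we replaced at most $t=2nw$ records. Group privacy gives
\[
\Pr[j\text{ is found}]\le\frac12+\frac{2e^{t\ve}}{wN}+\delta\,\frac{e^{t\ve}-1}{\ve}.
\]
By~\eqref{eq:small} the last term is at most $1/20$. For large $N$ the whole expression is at most $3/5$. Hence, with probability at least $1/4$, more than $k/5$ indices are not found. In that case $\tv(P,\hat H)>kw/10=\alpha$. The right side of~\eqref{eq:small} is $\Omega(d\log(\ve/\delta)/(\alpha\ve))$, which completes the proof.
\end{proof}

Each index that is not found contributes at least $\ve w/6$ to $\De(P,\hat H)$. So the same event gives $\De(P,\hat H)\ge\ve\alpha/3$. Taking the largest $\alpha\le1/10$ allowed by~\eqref{eq:small}, every private algorithm has error $\De=\Omega(\min\{\ve,\ d\log(\ve/\delta)/n\})$ with probability $1/4$ on some member of the class. This is the lower bound claimed after Theorem~\ref{thm:div}.

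\subsection{Instance Optimality}

The next lemma is essentially the lower bound of~\cite{CKM19}. We include a proof in our notation.

\begin{lemma}\label{lem:indist}
If $\cA$ is $(\ve,\delta)$-differentially private, then $\tv(\cA(P^m),\cA(Q^m))\le5\sqrt{m\De(P,Q)}$.
\end{lemma}
\begin{proof}
Write $\Delta=\De(P,Q)$ and assume $m\Delta<1$. Let $\tilde p$ equal $q$ where $|p-q|>\ve(p+q)$, and equal $p$ elsewhere. Then $\|\tilde p-p\|_1\le\Delta/\ve$ and $\|\sqrt{\tilde p}-\sqrt q\|_2^2\le\Delta$. Normalize $\tilde p$ to a distribution $P'$. This at most doubles each of the two norms, so $\tv(P,P')\le\Delta/\ve$ and $\|\sqrt{p'}-\sqrt q\|_2\le2\sqrt\Delta$.

The squared Hellinger distance is subadditive over products, so $\tv(P'^m,Q^m)\le2\sqrt{m\Delta}$. Next, couple $P^m$ and $P'^m$ so that they differ in at most $m\Delta/\ve$ records in expectation. Each changed record moves the output distribution by at most $e^\ve-1+\delta\le3\ve$ in total variation. The total is at most $2\sqrt{m\Delta}+3m\Delta$.
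\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:instance}]
By Theorem~\ref{thm:div}, with probability $9/10$ we have $\De(P,\hat H)\le1/(400m)$. Fix such an output and call it $Q$. Suppose that $\operatorname{dist}(\theta(Q),\theta(P))>2R_m(P,\theta)$ for some $\theta$. Then some private estimator lands in two disjoint balls, with probability at least $2/3$ under $P^m$ and $Q^m$ respectively. Its two output distributions are at distance at least $1/3$. Lemma~\ref{lem:indist} bounds this distance by $1/4$, a contradiction.
\end{proof}

\section{Applications}\label{sec:apps}

Let $N(d)=O\big(\frac d{\alpha^2}+\frac{d\log(d/\delta)}{\alpha\ve}\big)$ be the bound of Theorem~\ref{thm:tv} for constant $\zeta$. Here \emph{learnable} means privately learnable to error $(3+\zeta)\OPT+\alpha$, with output in the class.

\subsection{Exponential Families and Piecewise Polynomials}

\begin{corollary}
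Every exponential family with $k$ sufficient statistics is learnable from $N(k+1)$ samples, for any carrier and any parameter set. The densities on $\mathbb R$ with $t$ polynomial pieces of degree $q$ are learnable from $N(t(q+1))$ samples, with no restriction on the breakpoints.
\end{corollary}
\begin{proof}
In the first case, the Scheff\'e sets are affine halfspaces in the sufficient statistics, intersected with the support of the carrier. In the second, they are unions of $O(t(q+1))$ intervals.
\end{proof}

The bound for piecewise polynomials in~\cite{BKSW19} holds under pure privacy, but it grows with the size of the domain. For histograms ($q=0$), ours is tight up to constants when $t\ge5$ and $\delta\le\min\{\ve^2,1/t\}$. To see this, spread each atom in the proof of Theorem~\ref{thm:lower} over a unit interval.

\subsection{Uniform Distributions}

\begin{corollary}
Let $\cH$ consist of the uniform distributions on sets of finite positive measure from a family of VC dimension $d$. If $P\in\cH$, then with probability $9/10$ the algorithm of Theorem~\ref{thm:div} has $\tv(P,\hat H)=O(d\log(n/\delta)/(\ve n))$.
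\end{corollary}
\begin{proof}
Here $S_f=A\times[0,1/\mu(A))$, so the pseudo-dimension is $O(d)$. If $f,h$ are uniform on $A,A'$ with $\mu(A)\ge\mu(A')$, then $\tv(f,h)=f(A\setminus A')\le\De(f,h)/\ve$.
\end{proof}

\subsection{Mixtures}

We do not bound the dimension of a mixture class itself. It is enough to approximate the class by one of small dimension.

\begin{corollary}\label{cor:mix}
If $\cH$ has pseudo-dimension $d$, then the mixtures of $k$ members of $\cH$ are learnable from $N(kd\log(2k/\alpha))$ samples.
\end{corollary}
\begin{proof}
Let $\eta=\alpha/100$ and consider a mixture $\sum_iw_if_i$. Round each $w_i$ down to a multiple $\tilde w_i$ of $\eta/k$. Let $\phi_i(x)$ be $\tilde w_if_i(x)$ rounded down to an integer power of $1+\eta$, or $0$ if it vanishes. Let $\tilde f(x)$ be the sum of those $\phi_i(x)$ that are at least $(\eta/k)\max_j\phi_j(x)$. Then $\tilde f$ lies below the mixture and has mass at least $(1-\eta)^3$. Put the missing mass on one new point. The result is within $3\eta$ of the mixture.

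We bound the pseudo-dimension of these approximations. Fix $u>0$. The condition $\tilde f(x)>u$ holds if some $\phi_i(x)>u$, and it fails if all $\phi_i(x)\le u/k$. In the remaining case, all terms below $\eta u/k^2$ are dropped. So the condition is decided by comparing each $\tilde w_if_i(x)$ with the $K=O(\eta^{-1}\log(k/\eta))$ powers of $1+\eta$ in $[\eta u/k^2,(1+\eta)u]$. For $u=0$, one comparison per component suffices.

If $s\ge kd$ points over $\cX$ are shattered, Lemma~\ref{lem:patterns} therefore gives
\[
2^s\le(k/\eta+1)^k(esK/d)^{kd}.
\]
Hence $s=O(kd\log(k/\eta))$. The new point adds at most one to the dimension. Apply Theorem~\ref{thm:tv} to the approximations with accuracy $\alpha/2$, and return a mixture from which the output was built.
\end{proof}

For example, Gaussians in $\mathbb R^p$ have $d=O(p^2)$. When $\delta$ is inverse polynomial, Corollary~\ref{cor:mix} then matches the lower bound of~\cite{AMN24} up to logarithmic factors.

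\section{Conclusions}

For private density estimation, the dimension of a class can replace the size of a cover, and privacy adds $\Theta(d\log(1/\delta)/(\alpha\ve))$ samples in the worst case. We leave three questions open.
\begin{enumerate}
\item Our constant grows as $\zeta\to0$. Can the factor be exactly $3$ with the same sample size?
\item For sparse distributions $\log(1/\delta)$ multiplies the dimension, while for Gaussians it does not. Which property of a class decides this?
\item For which classes can the bound of Theorem~\ref{thm:tv} be attained in polynomial time?
\end{enumerate}

\end{document}
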